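\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddiv}{\operatorname{div}}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The evolutionary $p$-Laplace Signorini problem]{Interpolative geometry and gradient regularity in the Signorini problem for evolutionary $p$-Laplace type operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
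We prove that bounded weak solutions to the Signorini, or boundary thin obstacle, problem for evolutionary $p$-Laplace type operators have H\"older continuous spatial gradient up to the boundary, for every $1<p<\infty$. The vector field need not be variational, its coefficients are H\"older continuous, the boundary and the obstacle are of class $C^{1,\gamma}$, and the obstacle need not have a time derivative. The estimate holds in intrinsic cylinders which interpolate between the degenerate and the uniformly parabolic scaling. For the $p$-Laplace operator with smooth data we obtain every exponent below $1/2$ at points where the gradient does not vanish.
\end{abstract}

\maketitle

\section{Introduction}

We study the gradient of solutions to quasilinear parabolic equations under a unilateral boundary condition,
\begin{equation}\label{sig}
\begin{dcases}
u_t-\ddiv a(x,t,Du)=f&\text{in }\OO\equiv\Omega\times(0,T),\\
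\min\{u-\psi,\ \langle a(x,t,Du),\vec\nu\rangle\}=0&\text{on }\Sigma\equiv\Gamma\times(0,T).
\end{dcases}
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded domain, $\Gamma$ is a relatively open part of $\partial\Omega$, and $\vec\nu$ is the outer normal. We write $X=(x,t)$. The vector field satisfies $a(X,0)=0$ and the \emph{growth and monotonicity conditions}
\begin{equation}\label{asp}
\begin{dcases}
|a(X,z)-a(X,\tilde z)|\le L\,h(|z|+|\tilde z|)\,|z-\tilde z|,\\
\langle a(X,z)-a(X,\tilde z),z-\tilde z\rangle\ge L^{-1}h(|z|+|\tilde z|)\,|z-\tilde z|^2,
\end{dcases}
\end{equation}
where $L\ge1$ and
\begin{equation}\label{hp}
h(\tau)=(s+\tau)^{p-2},\qquad 1<p<\infty,\quad 0\le s\le1.
\end{equation}
We set $H(\tau)\equiv\tau h(\tau)$. The prototype is
\begin{equation}\label{model}
u_t=\ddiv(|Du|^{p-2}Du)\ \text{ in }\OO,\qquad \min\{u-\psi,\partial_{\vec\nu}u\}=0\ \text{ on }\Sigma .
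\end{equation}

Problem \eqref{sig} describes diffusion in a region bounded by a semipermeable wall, see \cite{DL}. The solution satisfies a Dirichlet condition on the unknown contact set and a conormal condition elsewhere on $\Sigma$. For $p=2$, the H\"older continuity of $Du$ has been known since the 1980s \cite{A,U}. For the stationary $p$-Laplace equation it was proved in \cite{AM}. \emph{Our purpose is to prove it for the evolutionary problem, in both the degenerate and the singular range.} As far as we know, this was open for every $p\neq2$, even for \eqref{model} with a flat boundary and $\psi=0$.

\subsection{The data}
Let $d(X,X_0)\equiv\max\{|x-x_0|,|t-t_0|^{1/2}\}$ and fix $\gamma\in(0,1]$. We assume that $\Gamma$ is of class $C^{1,\gamma}$, that $\psi$ and $D\psi$ are bounded, and that for all $X,X_0\in\overline\OO$,
\begin{equation}\label{data}
\begin{dcases}
|a(X,z)-a(X_0,z)|\le K\,d(X,X_0)^\gamma H(|z|),\qquad |f|\le K,\\
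|\psi(X)-\psi(X_0)-\langle D\psi(X_0),x-x_0\rangle|\le K\,d(X,X_0)^{1+\gamma}.
\end{dcases}
\end{equation}
In time, the obstacle is thus only H\"older continuous, with exponent $(1+\gamma)/2$.

\subsection{Intrinsic cylinders}
For $r,\mu>0$ we put
$$
Q_r(X_0;\mu)\equiv(B_r(x_0)\cap\Omega)\times(t_0-r^2/h(\mu),t_0].
$$
We write $Q_r(X_0)$ for the cylinder with the same base and height $r^2$. Following Kim and Nystr\"om \cite{KN}, we measure regularity at $X_0$ in the cylinders $Q_r(X_0;\vp(r))$, where
\begin{equation}\label{phi}
\vp(r)\equiv\max\{r^\alpha,|Du(X_0)|\}.
\end{equation}
Above the scale $|Du(X_0)|^{1/\alpha}$, these cylinders follow the scaling of a solution whose gradient vanishes at $X_0$. Below it, they are parabolic cylinders of fixed shape. Affine functions are always understood to be independent of time.

\subsection{Main results}
The notion of solution is given in Definition \ref{def:sol}. It is the weak form of the variational inequality associated with \eqref{sig}.

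\begin{theorem}[Regularity up to the boundary]\label{thm:main}
Assume \eqref{asp}, \eqref{hp} and \eqref{data}, and let $u$ be a bounded solution to \eqref{sig}. Then $u$ and $Du$ are continuous in $\OO\cup\Sigma$. Moreover, there is $\alpha\equiv\alpha(n,p,L,\gamma)\in(0,1)$ such that for every compact $\mathcal K\subset\OO\cup\Sigma$ the following holds with some $\lambda\ge1$. If $X_0\in\mathcal K$ and $\ell(x)\equiv u(X_0)+\langle Du(X_0),x-x_0\rangle$, then $|D\ell|\le\lambda$ and
\begin{equation}\label{main1}
|u-\ell|\le\lambda r^{1+\alpha}\quad\text{in }Q_r(X_0;\vp(r)),\qquad 0<r<1/\lambda .
\end{equation}
In addition,
\begin{equation}\label{main2}
|Du(X_1)-Du(X_2)|\le\lambda\,d(X_1,X_2)^{\alpha/2},\qquad X_1,X_2\in\mathcal K .
\end{equation}
The constant $\lambda$ depends only on $n,p,L,\gamma,K$, on the sets $\OO,\Gamma,\mathcal K$, and on the suprema of $|u|$, $|\psi|$ and $|D\psi|$.
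\end{theorem}

\begin{remark}
The constants do not depend on $s$, and $a(X,\cdot)$ is not required to be $C^1$ or to be a gradient. The boundedness of $u$ cannot be dropped when $p$ is close to $1$, since the equation then has locally unbounded weak solutions \cite{DB}. The theorem contains the stationary problem. We do not treat thin obstacles placed in the interior of $\Omega$, except when even reflection reduces them to \eqref{sig}.
\end{remark}

At nondegenerate points we come arbitrarily close to the optimal exponent $1/2$ of the linear theory.

\begin{theorem}[Regularity at nondegenerate points]\label{thm:half}
In the setting of Theorem \ref{thm:main}, let $X_0\in\Sigma$ and $Du(X_0)\ne0$. Suppose that $a(X_0,\cdot)$ is $C^1$ in $\R^n\setminus\{0\}$, with symmetric Jacobian. Then for every $\beta<\gamma/2$,
$$
\sup_{Q_r(X_0)}|u-\ell|=O(r^{1+\beta})\quad\text{as }r\to0 .
$$
In particular, every $\beta<1/2$ is admissible for \eqref{model} when $\gamma=1$.
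\end{theorem}

\begin{remark}
The condition $Du(X_0)\neq0$ holds at every contact point where the tangential gradient of $\psi$ is not zero. For $p>2$ it cannot be omitted, see Subsection \ref{sec:sharp}.
\end{remark}

\subsection{Proofs: flatness and the last degenerate scale}
From \cite{KN} we take the following scheme. One follows the solution through degenerate intrinsic cylinders by a blow-up argument, stops at the scale where a nonzero slope becomes visible, and linearizes from there on. In \cite{KN} the obstacle acts in the whole cylinder and the blow-up limits solve the equation without obstacle, so the known interior estimates apply to them. A thin obstacle survives the blow-up. We therefore have to prove that \emph{ancient solutions with bounded gradient are affine}.

To do so, we consider the largest affine function $\ell\le u$ which equals the obstacle on the boundary. If its flux points the wrong way or vanishes, the obstacle exerts no force on $u$. Otherwise $D\ell\ne0$. Then $u-\ell$ solves a uniformly parabolic equation, even where $Du$ vanishes, and a Hopf lemma at infinity gives $u=\ell$. No monotonicity formula or semiconvexity estimate is needed.

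It follows that a Lipschitz solution is close to an affine function at every small scale. Its slope changes slowly from one scale to the next, and it settles as soon as it is not small. This gives an alternative, Proposition \ref{prop:alt}, from which we derive both the gradient bound and \eqref{main1}.

\subsection{Organization of the paper}
Section \ref{sec:lit} discusses earlier work and sharpness, and Section \ref{sec:prel} contains preliminaries. In Section \ref{sec:frozen} we study problems with frozen data. Sections \ref{sec:ndeg} and \ref{sec:deg} treat the nondegenerate and the degenerate case. Theorems \ref{thm:main} and \ref{thm:half} are proved in Section \ref{sec:final}.

\section{Earlier work, our contribution and sharpness}\label{sec:lit}

For linear elliptic equations, $C^{1,\alpha}$ regularity in the Signorini problem is due to Caffarelli \cite{C}, and the optimal exponent $1/2$ to Athanasopoulos and Caffarelli \cite{AC}. The parabolic counterparts are due to Athanasopoulos \cite{A} and Ural'tseva \cite{U}, and to Danielli, Garofalo, Petrosyan and To \cite{DGPT}, respectively. Nonlinear problems which do not degenerate at $Du=0$ are treated, for instance, in \cite{MS,DS}.

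The results closest to ours are stationary. Andersson and Mikayelyan \cite{AM} proved $C^{1,\alpha}$ regularity for the $p$-harmonic thin obstacle problem. This was extended to variable exponents in \cite{BLOP}, and Orlicz growth was recently considered in \cite{BSS}. For the evolutionary $p$-Laplace equation, interior gradient regularity goes back to DiBenedetto and Friedman \cite{DF}, and the conormal and Dirichlet problems were studied by Lieberman \cite{Li1,Li2}. Obstacles acting in the whole cylinder are the subject of \cite{KMN,KN}. None of these works covers \eqref{model} with $p\ne2$.

Besides the geometry \eqref{phi}, we use several known ideas. The separation of degenerate and nondegenerate scales in obstacle problems appears already in \cite{ALS}. An alternative between decay of the gradient and nondegeneracy, based on truncated derivatives, is central in \cite{DF}. Section \ref{sec:ndeg} is a small perturbation argument in the spirit of Savin \cite{Sa}. Lemma \ref{lem:flux} is an inequality of Lewy--Stampacchia type, and the doubling of the space variable in Proposition \ref{prop:liou} is Kruzhkov's device. Proposition \ref{prop:unif} is a result of the same kind as \cite{U}. We prove it because we need it for fields which are merely Lipschitz.

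\subsection{A discussion of sharpness}\label{sec:sharp}
For $p=2$, the solution $\operatorname{Re}(x_1+ix_n)^{3/2}$ shows that Theorem \ref{thm:half} fails for $\beta>1/2$. We do not decide the case $\beta=1/2$. For $p>2$, the following solutions to \eqref{model} in $\{x_n>0\}$, with $\psi=0$, restrict the exponent at degenerate points.
\begin{itemize}
\item By \cite{Ar}, the planar sector $|\theta|<\pi/3$ carries an even, positive $p$-harmonic function $r^{1+\alpha_p}\omega(\theta)$ which vanishes on the sides, where
$$
\alpha_p=\frac{2}{\sqrt{p^2+32(p-1)}-p}.
$$
Reflect it oddly across $\theta=\pi/3$. The result is positive with zero flux on $\theta=0$, negative for $\pi/3<\theta<\pi$, and zero on $\theta=\pi$. Hence it solves \eqref{model}, and $\alpha_p<1/2$ for every $p>2$.
\item The traveling wave $c_p(x_1+t)_+^{(p-1)/(p-2)}$ is nonnegative and has zero flux. Thus the H\"older exponent of $Du$ in $x$ is at most $1/(p-2)$, and there is no exponent independent of $p$.
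\end{itemize}
We do not identify the best exponent in Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Concept of solutions}
Test functions are $C^1$ and compactly supported in $\OO\cup\Sigma$. We write $\mathrm dS$ for the surface measure on $\Sigma$ and omit $\mathrm dx\,\mathrm dt$. Suprema and infima are essential ones.

\begin{definition}\label{def:sol}
Let $u\in L^p(0,T;W^{1,p}(\Omega))$ be bounded, and set $G\equiv a(X,Du)$. We call $u$ a solution to \eqref{sig} if $u\ge\psi$ a.e.\ on $\Sigma$ and there is a Radon measure $\m\ge0$ on $\Sigma$ such that, for all test functions $\phi\ge0$,
\begin{align}
\mathcal L(\phi)&\equiv\iint\big(-u\phi_t+\langle G,D\phi\rangle-f\phi\big)=\int\phi\dd\m,\label{weak}\\
\mathcal E(\phi)&\equiv\iint\big(-\tfrac12u^2\phi_t+\langle G,D(u\phi)\rangle-fu\phi\big)\le\int\psi\phi\dd\m.\label{energy}
\end{align}
If \eqref{weak} holds with $\m=0$, we say that $u$ solves the conormal problem.
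\end{definition}

The usual weak variational inequality asks that
$$
\iint\Big((v_t-f)(v-u)\phi+\tfrac12(v-u)^2\phi_t+\langle G,D((v-u)\phi)\rangle\Big)\ge0
$$
for all $v\in C^1$ with $v\ge\psi$ on $\Sigma$. This says $\mathcal L(v\phi)\ge\mathcal E(\phi)$, and so it follows from \eqref{weak} and \eqref{energy}. Conversely, replace $v$ by $v+N\zeta$, with $\zeta\ge0$ on $\Sigma$, and let $N\to\infty$. This shows that $\mathcal L$ is a nonnegative measure on $\Sigma$. Letting $v\to\psi$ uniformly then gives \eqref{energy}.

\subsection{Flattening and scaling}
Locally $\Omega=\{x_n>\sigma(x')\}$ with $\sigma\in C^{1,\gamma}$ and $|D\sigma|\le1$. The map $x\mapsto(x',x_n-\sigma(x'))$ has Jacobian matrix $B$ with $\det B=1$, and it replaces $a$ by $Ba(X,B^Tz)$. This preserves \eqref{asp}, with $c(n,p)L$ in place of $L$, as well as \eqref{data}, with a new $K$, and the symmetry of $\partial_za$.

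From now on we work locally in $\{x_n>0\}$, with $\psi=\psi(x',t)$. Formally, $\m=-a_n(X,Du)\dd S$. Centers of cylinders are arbitrary points of $\{x_n\ge0\}$, so interior cylinders are included. We write $Q_r\equiv Q_r(0)$, $\Sigma_r$ for its flat side, and $D'$ for the gradient in $x'$.

We also allow more general $h$. A \emph{weight} is a continuous function $h>0$ on $(0,\infty)$ such that $h(\tau)/h(\sigma)$ lies between $1$ and $(\tau/\sigma)^{p-2}$ for all $\sigma,\tau>0$. Examples are \eqref{hp} and $h\equiv1$. Weights are monotone and doubling, and
$$
H(\tau)/H(\sigma)\ge(\tau/\sigma)^{\min\{1,p-1\}}\quad\text{for }\tau\ge\sigma.
$$
If $h$ and $1/h$ are bounded, we read Definition \ref{def:sol} with $p=2$. By the Arzel\`a--Ascoli theorem, the set of pairs $(h,a(z))$ with $h(1)=1$, $a(0)=0$ and \eqref{asp} is compact under locally uniform convergence.

\emph{Rescaling} $Q_\varrho(X_0;\mu)$ means passing to
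$$
\tilde u(x,t)\equiv\frac{u\big((x_0',0)+\varrho x,\ t_0+\varrho^2t/h(\mu)\big)}{\mu\varrho},
$$
and likewise for $\psi$. The function $\tilde u$ is a solution in a unit cylinder, with field $a(\cdot,\mu z)/H(\mu)$, weight $h(\mu\,\cdot)/h(\mu)$, and the same $L$. The constant in \eqref{data} becomes
\begin{equation}\label{Kscale}
K(\varrho,\mu)\equiv K\max\Big\{\bar\varrho^{\,\gamma},\ \frac{\bar\varrho^{\,1+\gamma}}{\mu\varrho},\ \frac{\varrho}{H(\mu)}\Big\},\qquad\bar\varrho\equiv\varrho\max\{1,h(\mu)^{-1/2}\}.
\end{equation}
A solution in $Q_1(X_0)$ is \emph{normalized} if $h(1)=1$, $K\le1$ and $|Du|\le1$. For such $u$, testing the equation with a spatial bump function in an interior ball of radius $r/2$ gives
\begin{equation}\label{osc}
\osc_{Q_r(X_1)}u\le c(n,L)\,r\quad\text{whenever }Q_r(X_1)\subset Q_1(X_0).
\end{equation}

\subsection{Technical tools}
We call $v_t=\ddiv(Y+F)+f$ \emph{uniformly parabolic} if $|Y|\le L|Dv|$ and $\langle Y,Dv\rangle\ge L^{-1}|Dv|^2$. Then $Y=BDv$ for a bounded, measurable, uniformly elliptic matrix $B$. We use the following classical facts \cite{LSU,T}.
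\begin{itemize}
\item[(L1)] Subsolutions satisfy
$$
\sup_{Q_{r/2}(X_0)}v_+\le c\Big(\fint_{Q_r(X_0)}v_+^2\Big)^{1/2}+cr\|F\|_\infty+cr^2\|f\|_\infty .
$$
It suffices that the inequality can be tested with $(v-k)_+\phi^2$ for $k\ge0$.
\item[(L2)] Let $F=0$ and $f=0$. Solutions obey a scale invariant H\"older estimate, so bounded solutions in $\R^n\times(-\infty,0]$ are constant. Nonnegative solutions obey the Harnack inequality. Nonnegative supersolutions in $B_2\times(-2,0)$ satisfy, for $0<\sigma<1/2$,
$$
\iint_{B_1\times(-1,-2\sigma)}v\le c(n,L,\sigma)\inf_{B_1\times(-\sigma,0)}v .
$$
\end{itemize}
By even reflection, these facts hold up to $\{x_n=0\}$ under the conormal condition. By odd reflection, (L1) and the H\"older estimate also hold under a zero Dirichlet condition.

\begin{lemma}[Chain rule]\label{lem:chain}
Let $u$ be a solution, $\phi\ge0$ a test function, and $P$ a Lipschitz function with primitive $\mathcal P$. Let the subscript $i$ denote mollification in $(x',t)$ at scale $1/i$. Then
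\begin{equation}\label{compl}
\int(u_i-\psi_i)\,\phi\,\m_i\dd S\to0 ,
\end{equation}
and the following hold.
\begin{itemize}
\item[(i)] For $v\in C^1$,
\begin{multline*}
\iint\Big(-\mathcal P(u-v)\phi_t+(v_t-f)P(u-v)\phi+\langle G,D(P(u-v)\phi)\rangle\Big)\\=\int P(\psi-v)\phi\dd\m .
\end{multline*}
\item[(ii)] The measure $\m$ vanishes on each open subset of $\Sigma$ where $\inf(u-\psi)>0$.
\item[(iii)] Let $\tilde u$ be a solution with the same $f$ and $\psi$ and with flux $\tilde G$. If $P$ is nondecreasing and $P(0)=0$, then
$$
\iint\Big(-\mathcal P(u-\tilde u)\phi_t+\langle G-\tilde G,D(P(u-\tilde u)\phi)\rangle\Big)\le0 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Testing the mollified equation with $u_i\phi$ gives $\int u_i\phi\,\m_i\dd S\to\mathcal E(\phi)$. On the other hand, $\int\psi_i\phi\,\m_i\dd S\to\int\psi\phi\dd\m$. Since $u_i\ge\psi_i$, \eqref{energy} implies \eqref{compl}, and (ii) follows. For (i), test with $P(u_i-v)\phi$ and use $|P(u_i-v)-P(\psi_i-v)|\le c(u_i-\psi_i)$. For (iii), test the difference of the mollified equations with $P(u_i-\tilde u_i)\phi$, and note that on $\Sigma$,
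$$
P(u_i-\tilde u_i)(\m_i-\tilde\m_i)\le c(u_i-\psi_i)\m_i+c(\tilde u_i-\psi_i)\tilde\m_i .
$$
\end{proof}

We call the problem \emph{frozen} if $a=a(z)$, $f=0$ and $\psi$ is affine.

\begin{lemma}[Flux bound]\label{lem:flux}
Let $u$ solve a frozen problem. Suppose that $u\ge\ell$, where $\ell$ is affine and $\ell=\psi$ on $\{x_n=0\}$. Then $\m\le(-a_n(D\ell))_+\dd S$.
\end{lemma}

\begin{proof}
Let $Y\equiv a(Du)-a(D\ell)$, which vanishes a.e.\ on $\{u=\ell\}$. Apply Lemma \ref{lem:chain}(i) with $v=\ell$ and $P(\tau)=(1-\tau/\e)_+$. Since $P'\le0$ and $a$ is monotone,
$$
\int\phi\dd\m+a_n(D\ell)\int P(u-\ell)\phi\dd S\le\e\iint|\phi_t|+\iint_{\{0<u-\ell<\e\}}|Y||D\phi| .
$$
Now use $0\le P(u-\ell)\le1$ and let $\e\to0$.
\end{proof}

In the next two lemmas the fields need not vanish at $z=0$.

\begin{lemma}[Barriers]\label{lem:bar}
There are $\eta\in(0,1)$ and $c_0$, depending on $n$ and $L$, with the following property. Let $\delta>0$. Let $b=b(z)$ be continuous and monotone, and satisfy \eqref{asp} with $h\equiv1$ for $z,\tilde z\in B_{c_0\delta}$. Let $W_t=\ddiv b(DW)$ in $\{|x'|<2,\ 0<x_n<\eta,\ -2<t\le0\}$. Then, for $|x'|<1$, $0<x_n<\eta$ and $-1<t\le0$:
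\begin{itemize}
\item[(a)] $W\ge\delta x_n/\eta$, provided that $W\ge0$, and $W\ge2\delta$ on $\{x_n=\eta\}$;
\item[(b)] $W\ge-2\delta x_n/\eta$, provided that $|W|\le\delta$, and $W\ge0$ on $\{x_n=0\}$;
\item[(c)] $W\le2\delta x_n/\eta$, provided that $|W|\le\delta$, that $W$ solves the Signorini problem for $b$ with zero obstacle, and that $b_n\le0$ in $B_{c_0\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $|x_0'|<1$ and $t_0\in(-1,0]$. Put $q\equiv|x'-x_0'|^2+t_0-t$ and
$$
\Phi^-\equiv\frac{x_n}\eta+\frac{x_n^2}{\eta^2}-2q,\qquad\Phi^+\equiv\frac{2x_n}\eta-\frac{x_n^2}{\eta^2}+q .
$$
We work in the box $\{|x'-x_0'|<1,\ 0<x_n<\eta,\ t_0-1<t\le t_0\}$. Choose $\eta$ with $L^{-1}\eta^{-2}\ge2nL+1$, and then $c_0>\sup|D\Phi^\pm|$. Then $\delta\Phi^-$ and $-\delta\Phi^+$ are subsolutions and $\delta\Phi^+$ is a supersolution. This is a direct computation for smooth $b$, and the general case follows by mollifying $b$.

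On the parabolic boundary of the box, $\Phi^-\le2$ on the face $x_n=\eta$ and $\Phi^-\le0$ elsewhere. Likewise, $\Phi^+\ge0$ on the face $x_n=0$ and $\Phi^+\ge1$ elsewhere. The comparison principle gives $W\ge\delta\Phi^-$ in (a) and $W\ge-\delta\Phi^+$ in (b).

In (c) we test with $(W-\delta\Phi^+)_+$. By Lemma \ref{lem:chain}(i), the measure does not contribute. The boundary term of the barrier has the right sign, since $b_n(\delta D\Phi^+)\le0$. Hence $W\le\delta\Phi^+$. As $(x_0',t_0)$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
Let $\partial_tw_j=\ddiv Y_j+f_j$ in a cylinder $Q_r(X_0)$, with $Y_j=b_j(X,Dw_j)+F_j$. Assume that:
\begin{itemize}
\item $w_j$ is bounded in $L^\infty$, and $Dw_j$, $Y_j$ are bounded in $L^2$;
\item $F_j\to0$ and $f_j\to f$ in $L^2$;
\item $b_j$ is continuous, monotone in $z$, and $b_j\to b$ uniformly for bounded $z$.
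\end{itemize}
Then along a subsequence $w_j\to w$ in $L^2$, the traces converge in $L^2$, and $Y_j\rightharpoonup b(X,Dw)$.

Suppose also that $w_j$ satisfies \eqref{weak} and \eqref{energy} with $G=Y_j$ and continuous obstacles $\psi_j\to\psi$ uniformly, and that $(\psi_j-w_j)_+\to0$ in $L^2(\mathrm dS)$. Then $w$ solves the Signorini problem with data $b,f,\psi$.
\end{lemma}

\begin{proof}
The Aubin--Lions lemma and the interpolation inequality for traces give the convergence of $w_j$. Let $Y$ be the weak limit of $Y_j$. Let $\phi\ge0$ vanish near $\{x_n=0\}$. Testing with $w_j\phi$, and the limit equation with $w\phi$, we find
\begin{equation}\label{divcurl}
\iint\phi\langle Y_j,Dw_j\rangle\to\iint\phi\langle Y,Dw\rangle .
\end{equation}
Hence $\langle Y-b(X,z),Dw-z\rangle\ge0$ a.e.\ for all $z$, and $Y=b(X,Dw)$ by Minty's argument.

By \eqref{weak}, the measures converge weakly$^*$, and \eqref{weak} holds in the limit. Since $\langle b_j(X,z)-b_j(X,0),z\rangle\ge0$, \eqref{divcurl} implies $\liminf\iint\phi\langle Y_j,Dw_j\rangle\ge\iint\phi\langle Y,Dw\rangle$ for every test function $\phi\ge0$. Thus \eqref{energy} also passes to the limit.
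\end{proof}

\section{Analysis of frozen problems}\label{sec:frozen}

\subsection{Ancient solutions}
An \emph{ancient solution} is a solution of a frozen problem in $\{x_n>0\}\times(-\infty,0]$ with bounded gradient. We write $u_R(x,t)\equiv u(Rx,R^2t)/R$. By \eqref{osc}, the blow-downs $u_R$ converge locally uniformly along some sequence $R_j\to\infty$.

\begin{lemma}\label{lem:dich}
If $u$ is an ancient solution, then $\m=0$ or $u$ is affine.
\end{lemma}

\begin{proof}
As $Du$ is bounded, there is a largest $k\in\R$ such that $u\ge\ell\equiv\psi(x')+kx_n$. Let $\xi\equiv D\ell$. If $a_n(\xi)\ge0$, then $\m=0$ by Lemma \ref{lem:flux}.

Suppose that $a_n(\xi)<0$, so that $\xi\ne0$. The function $W\equiv u-\ell\ge0$ solves the Signorini problem with zero obstacle for $b\equiv a(\xi+\cdot)$. This field satisfies the hypothesis of Lemma \ref{lem:bar} for all small $\delta$, with a new $L$. Since $|Du|+|\xi|$ is bounded above and away from zero, the equation $W_t=\ddiv(a(Du)-a(\xi))$ is uniformly parabolic. Let $W_{R_j}\to W_\infty$.

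If $W_\infty\not\equiv0$, it is positive at some point with $x_n>0$ and $t<0$. After multiplying all $R_j$ by one constant, we may assume that $t<-2$ at this point. The Harnack inequality gives a small $\delta>0$ such that, for large $j$,
$$
W_{R_j}\ge2\delta\quad\text{on }\{|x'|\le2,\ x_n=\eta,\ -2\le t\le0\}.
$$
Apply Lemma \ref{lem:bar}(a), scale back and let $j\to\infty$. We get $W\ge\delta x_n/\eta$ everywhere, which contradicts the choice of $k$.

Hence $W_\infty\equiv0$. For every small $\delta$, Lemma \ref{lem:bar}(c) now applies to $W_{R_j}$ when $j$ is large. It gives $W\le2\delta x_n/\eta$ everywhere, and so $W\equiv0$.
\end{proof}

\subsection{Uniformly parabolic problems}

\begin{proposition}\label{prop:unif}
Let $a=a(z)$ satisfy $a(0)=0$ and \eqref{asp} with $h\equiv1$. Let $|w|\le1$ and $w_t=\ddiv a(Dw)$ in $Q_1$. On $\Sigma_1$, assume the zero Dirichlet condition, the conormal condition, or the Signorini condition with $\psi=0$. Then for each $X_0\in\overline{Q_{1/2}}$ there is an affine $\ell$ with $|D\ell|\le c$ and
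$$
|w-\ell|\le cr^{1+\alpha_0}\quad\text{in }Q_r(X_0),\qquad0<r\le1/2 .
$$
Here $c$ and $\alpha_0\in(0,1)$ depend only on $n$ and $L$. The same holds for solutions in an interior cylinder.
\end{proposition}

\begin{proof}
All estimates below are local, away from the bottom and the curved side of $Q_1$. We write $G\equiv a(Dw)=(G',J)$. By \eqref{asp}, $\partial_nw$ is a Lipschitz function of $(D'w,J)$.

\emph{Step 1. The interior, Dirichlet and conormal cases.}
The Caccioppoli inequality bounds $Dw$ in $L^2$. Difference quotients of $w$ in $x'$ or $t$ solve uniformly parabolic equations, with the same homogeneous boundary condition. Let $v$ be a backward difference quotient in $t$, let $[G]$ be the corresponding Steklov average, and let $\phi$ be a cutoff function. The equation for $w$ and the Caccioppoli inequality for $v$ give
\begin{equation}\label{wt}
\|\phi v\|_2^2=-\iint\langle[G],D(\phi^2v)\rangle\le c\|\phi^2Dv\|_2+c\|\phi v\|_2\le c\|\phi v\|_2 .
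\end{equation}
So $w_t$ is bounded in $L^2$. By (L1) and (L2), $D'w$ and $w_t$ are bounded and H\"older continuous with respect to $d$, with some exponent $\alpha_0$. The Caccioppoli inequality then yields
$$
\fint_{Q_r(X_0)}|DD'w|^2\le cr^{2\alpha_0-2},\qquad\fint_{Q_r(X_0)}|Dw_t|^2\le cr^{-2}.
$$
Since $\partial_nJ=w_t-\ddiv'G'$, we have
\begin{equation}\label{DJ}
|DJ|\le|w_t|+c|DD'w| .
\end{equation}
Also $|J_t|\le L|Dw_t|$. By the Poincar\'e inequality and Campanato's criterion, $J$ is $\alpha_0$-H\"older continuous, and hence so is $Dw$. Together with $|w_t|\le c$, this proves the claim.

\emph{Step 2. A gradient bound in the Signorini case.}
A rescaled form of Lemma \ref{lem:bar}(b) gives $w\ge-cx_n$, so $\m\le c\dd S$ by Lemma \ref{lem:flux}. Lemma \ref{lem:chain}(iii) provides the Caccioppoli inequality and (L1) for $\pm w$ and for its difference quotients in $x'$ and $t$. Thus $D'w$ is bounded and $DD'w\in L^2$.

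In \eqref{wt} there is now a boundary term. It is at most $c\int\phi^2|v|\dd S\le c\|D(\phi^2v)\|_1$, so again $w_t\in L^2$. By \eqref{DJ}, $D^2w\in L^2$ up to $\{x_n=0\}$. The trace of $-J$ is the density of $\m$, so the trace of $\partial_nw$ is bounded by a constant $c$. As $\partial_nw$ solves a uniformly parabolic equation, (L1) applies to $\pm\partial_nw-c$. We conclude that $|Dw|\le c$ in $Q_{3/4}$.

\emph{Step 3. Decay at boundary points.}
We claim that for some $\theta\equiv\theta(n,L)>0$ one of the following holds:
\begin{itemize}
\item $|w|\le\varrho/2$ in $Q_\varrho$ for some $\varrho\in[\theta,1/2]$;
\item $w$ satisfies the Dirichlet or the conormal condition on all of $\Sigma_\theta$.
\end{itemize}
Suppose that $w_j$ violates this with $\theta=j^{-2}$, and let $\tilde w_j\equiv(w_j)_{1/j}$. If $\tilde w_j(0)$ stays away from zero along a subsequence, then Step 2, \eqref{osc} and Lemma \ref{lem:chain}(ii) give the conormal condition for $\tilde w_j$ in a fixed cylinder. This is a contradiction.

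Otherwise, by Lemma \ref{lem:stab}, a subsequence converges locally uniformly to an ancient solution $\tilde w$ with $\tilde w(0)=0$. Ancient conormal solutions are affine, by Step 1 applied in $Q_R$ with $R\to\infty$. So $\tilde w$ is affine by Lemma \ref{lem:dich}, and the boundary condition forces $\tilde w=kx_n$ with $k\le0$. If $k=0$, the first alternative holds with $\varrho=1/j$ for large $j$. If $k<0$, Lemma \ref{lem:bar}(c) applied to $\tilde w_j-kx_n$ gives $\tilde w_j=0$ on $\Sigma_1$. This proves the claim.

Decrease $\alpha_0$ so that $\theta^{\alpha_0}\ge1/2$. As long as the first alternative occurs, iteration gives radii with $\varrho_0=1$ and $\theta\le\varrho_{i+1}/\varrho_i\le1/2$, such that
$$
|w|\le2^{-i}\varrho_i\le\varrho_i^{1+\alpha_0}\quad\text{in }Q_{\varrho_i}.
$$
If this never stops, take $\ell=0$. If it stops at $\varrho_i$, apply Step 1 in $Q_{\theta\varrho_i}$. This proves the proposition at the origin, and likewise at the other boundary points.

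Finally, let $x_{0,n}>0$, and let $\tilde\ell$ be the affine function found at $(x_0',0,t_0)$. Apply the interior estimate to $w-\tilde\ell$ at the scale $x_{0,n}$, and use the boundary estimate at larger scales.
\end{proof}

\section{The nondegenerate case}\label{sec:ndeg}

Fix $\kappa\in(0,1)$. In this section $u$ is a solution in $Q_1(X_0)$, $h(1)=1$, and constants depend only on $n,p,L,\gamma,\kappa$.

\begin{proposition}\label{prop:ndeg}
There are $\alpha_1,\delta_0\in(0,1)$ and $c\ge1$ such that the following holds. Let $\ell$ be affine with $|D\ell|\le2$. Assume that for some $0<\delta\le\delta_0$,
\begin{equation}\label{flat}
|u-\ell|\le\delta\ \text{ in }Q_1(X_0),\qquad K\le\delta^2 .
\end{equation}
Assume also that either
$$
\mathrm{(I)}\ \ |Du|\le1\text{ and }|D\ell|\ge2\kappa,\qquad\text{or}\qquad\mathrm{(II)}\ \ h\equiv1 .
$$
Then there is an affine $\ell_*$ with $|D\ell_*-D\ell|\le c\delta\le\kappa$ and
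$$
|u-\ell_*|\le c\delta r^{1+\alpha_1}\quad\text{in }Q_r(X_0),\qquad0<r\le1 .
$$
\end{proposition}

No gradient bound is assumed in (II). We shall use that case to show that regularized solutions are Lipschitz.

\begin{lemma}\label{lem:impr}
There are $\theta,\delta_0\in(0,1)$ and $\alpha_1\in(0,\gamma/2]$ with the following property. Assume the hypotheses of Proposition \ref{prop:ndeg}, with the bounds $2$ and $2\kappa$ on $|D\ell|$ relaxed to $3$ and $\kappa$. Then $|u-\tilde\ell|\le\delta\theta^{1+\alpha_1}$ in $Q_\theta(X_0)$ for some affine $\tilde\ell$.
\end{lemma}

\begin{proof}
The constants $\theta\le1/16$ and $\alpha_1$ are fixed in Step 2, independently of the sequence below. Suppose that the conclusion fails for $u_j$, $\ell_j$ and $\delta_j\to0$, with centers $X_j=(d_je_n,0)$. We treat the case $d_j<1/8$, in which $Q_{7/8}\subset Q_1(X_j)$. If $d_j\ge1/8$, the same argument applies in $Q_{1/8}(X_j)$ with no boundary terms. We pass to subsequences freely.

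Write $\xi_j\equiv D\ell_j$ and $a^j\equiv a_j(X_j,\cdot)$, and set
$$
w_j\equiv\frac{u_j-\ell_j}{\delta_j},\quad\chi_j\equiv\frac{\psi_j-\ell_j}{\delta_j},\quad b_j(z)\equiv\frac{a^j(\xi_j+\delta_jz)-a^j(\xi_j)}{\delta_j},\quad g_j\equiv\frac{a^j_n(\xi_j)}{\delta_j}.
$$
Then $|w_j|\le1$, and $w_j$ solves the Signorini problem with obstacle $\chi_j$, a right-hand side of size $\delta_j$, and flux
$$
b_j(Dw_j)+g_je_n+F_j,\qquad|F_j|\le3\delta_j+\delta_j^2|Dw_j| .
$$
Here we dropped a constant tangential vector, which does not affect \eqref{weak} or \eqref{energy}. Let $\m_j$ be the corresponding measure.

In case (I) we have $\kappa\le|Du_j|+|\xi_j|\le4$. So in both cases the flux $b_j(Dw_j)$ is uniformly parabolic, with a constant $L'\equiv L'(p,L,\kappa)$. Moreover, $b_j\to b$ locally uniformly, where $b$ satisfies \eqref{asp} with $h\equiv1$ and $L'$. Finally, $\delta_j|g_j|\le c$, and $|\chi_j-\chi_j^0|\le\delta_j$ for some affine $\chi_j^0(x')$.

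\emph{Step 1. Energy bound.} We may assume that one of two cases occurs for all $j$.
\begin{itemize}
\item[(A)] $\chi_j<-2$ on $\Sigma_{3/4}$. Then $\m_j=0$ there, and we reset $\chi_j^0\equiv0$.
\item[(B)] $\chi_j\ge-2$ somewhere on $\Sigma_{3/4}$. Since $\chi_j\le1$ on $\Sigma_{7/8}$, the coefficients of $\chi_j^0$ are bounded by $c$, and $\chi_j\to\chi^0$ uniformly, with $\chi^0$ affine.
\end{itemize}
Let $\phi$ be a cutoff function for $Q_{3/4}$ which equals $1$ on $Q_{5/8}$, and let $I_j\equiv\|\phi Dw_j\|_2$. Testing with $\phi^2$ and with $(w_j-\chi_j^0)\phi^2$, we obtain
\begin{gather*}
\Big|\int\phi^2\dd\m_j+g_j\int\phi^2\dd S\Big|\le c(1+I_j),\\
c^{-1}I_j^2-g_j\int(w_j-\chi_j^0)\phi^2\dd S\le c(1+I_j)+\delta_j\int\phi^2\dd\m_j .
\end{gather*}
In case (A), the first line gives $|g_j|\le c(1+I_j)$, and the second then gives $I_j+|g_j|\le c$. In case (B), the first line and $\delta_j|g_j|\le c$ bound $g_j$ and $\delta_j\int\phi^2\dd\m_j$ from above by $c(1+I_j)$. Replacing $\chi_j^0$ by $\chi_j$ in the second line costs at most $c\delta_j|g_j|\le c$. Since $0\le w_j-\chi_j\le c$, we arrive at
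\begin{equation}\label{gbound}
I_j\le c,\qquad g_j\le c,\qquad|g_j|\int(w_j-\chi_j)\phi^2\dd S\le c .
\end{equation}

\emph{Step 2. The limit.} Let $g_j\to g\in[-\infty,c]$. By Lemma \ref{lem:stab}, $w_j\to w$ in $L^2(Q_{5/8})$ and $w_t=\ddiv b(Dw)$. In case (A), $w$ solves the conormal problem for $b+ge_n$. In case (B) with $g=-\infty$, \eqref{gbound} gives $w=\chi^0$ on $\Sigma_{5/8}$. In case (B) with $g$ finite, $w$ solves the Signorini problem for $b+ge_n$ with obstacle $\chi^0$. If moreover $g\le-c_1$, with $c_1$ a large constant, a rescaled form of Lemma \ref{lem:bar}(c) applied to $w-\chi^0$ gives $w=\chi^0$ on $\Sigma_{1/2}$.

Thus either $w-\chi^0$ vanishes on $\Sigma_{1/2}$, or $|g|\le c$. In the latter case we subtract $\chi^0+kx_n$ from $w$, where $b_n(D\chi^0+ke_n)+g=0$, so that $|k|\le c$. In each case Proposition \ref{prop:unif} applies in $Q_{1/2}$ with a translated field. Hence $w$ is continuous in $\overline{Q_{1/4}}$, and there are affine $\hat\ell_j$ with
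\begin{equation}\label{limit}
|w-\hat\ell_j|\le c_2\theta^{1+\alpha_0}\quad\text{in }Q_\theta(X_j).
\end{equation}
The constants $c_2$ and $\alpha_0$ do not depend on the sequence. We fix any positive $\alpha_1<\alpha_0$ with $\alpha_1\le\gamma/2$, and then $\theta$ with $c_2\theta^{\alpha_0}\le\theta^{\alpha_1}/2$.

\emph{Step 3. Uniform convergence.} Let $Q_\varrho(X)\subset Q_{1/4}$, and put
$$
k^+\equiv\sup_{Q_\varrho(X)}w+\varrho,\qquad k^-\equiv\inf_{Q_\varrho(X)}w-\varrho .
$$
For large $j$ we have $\chi_j<k^+$ on the flat side of this cylinder. By Lemma \ref{lem:chain}(i), $\m_j$ does not contribute when we test with $(w_j-k)_+\phi^2$ for $k\ge k^+$. As $g_j\le c$, (L1) applies to $w_j-k^+$ with bounded $F$.

If $g$ is finite, (L1) also applies to $k^--w_j$, because $\m_j\ge0$. If $g=-\infty$, it applies because $w_j\ge\chi_j>k^-$ on the flat side. By the $L^2$ convergence, for large $j$,
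$$
k^--C\varrho\le w_j\le k^++C\varrho\quad\text{in }Q_{\varrho/2}(X),
$$
with $C$ independent of $j$, $X$ and $\varrho$. Since $w$ is continuous, a finite covering shows that $w_j\to w$ uniformly in $Q_{3/16}$. By \eqref{limit}, the function $\ell_j+\delta_j\hat\ell_j$ satisfies the conclusion for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ndeg}]
The base of $Q_r(X_0)$ contains a ball of radius $r/2$. Therefore every affine $\ell$ satisfies
\begin{equation}\label{slope}
|D\ell|\le\frac2r\sup_{Q_r(X_0)}|\ell| .
\end{equation}
Rescaling $Q_{\theta^i}(X_0)$ replaces $K$ by $K\theta^{i\gamma}\le(\delta\theta^{i\alpha_1})^2$. So Lemma \ref{lem:impr} can be iterated from $\ell_0=\ell$. It gives affine $\ell_i$ with $|u-\ell_i|\le\delta\theta^{i(1+\alpha_1)}$ in $Q_{\theta^i}(X_0)$. By \eqref{slope}, $|D\ell_{i+1}-D\ell_i|\le4\delta\theta^{i\alpha_1-1}$. After decreasing $\delta_0$, these increments sum to at most $\kappa$, so all slopes stay in the range required by the lemma. We take $\ell_*\equiv\lim\ell_i$.
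\end{proof}

\section{The degenerate case}\label{sec:deg}

The goal of this section is the following alternative.

\begin{proposition}\label{prop:alt}
Let $\kappa\equiv1/14$. There are $\sigma,\alpha_1\in(0,1)$ and $c\ge1$, depending on $n,p,L,\gamma$, such that every normalized solution in $Q_1(X_0)$ satisfies one of the following.
\begin{itemize}
\item[(D)] $|Du|\le1/2$ in $Q_\sigma(X_0)$.
\item[(N)] There is an affine $\ell$ with $\kappa\le|D\ell|\le2$ such that $|u-\ell|\le cr^{1+\alpha_1}$ in $Q_r(X_0)$ for all $r\le\sigma$.
\end{itemize}
\end{proposition}

\subsection{A Liouville theorem}

\begin{proposition}\label{prop:liou}
Every ancient solution is affine. The same holds for solutions of $u_t=\ddiv a(Du)$ with bounded gradient, either in $\R^n\times(-\infty,0]$, or in $\{x_n>0\}\times(-\infty,0]$ with the conormal condition.
\end{proposition}

By Lemma \ref{lem:dich}, only the last two cases need a proof. We may assume that $|Du|\le1$ and $h(1)=1$. In the whole space, $Q_R$ stands for the full cylinder.

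\begin{lemma}\label{lem:tang}
Let $u$ be as in one of these two cases. Let $e$ be a unit vector, with $e\perp e_n$ in the conormal case. If $M\equiv\sup\partial_eu>0$, then $\fint_{Q_R}(M-\partial_eu)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $\Delta_\tau$ be the difference quotient in the direction $e$ with step $\tau>0$. Set
$$
v_\tau\equiv\Delta_\tau u,\qquad G_\tau\equiv\Delta_\tau a(Du),\qquad\mathcal D_\tau\equiv\langle G_\tau,Dv_\tau\rangle\ge0 .
$$
Then $-1\le v_\tau\le M$ and $\partial_tv_\tau=\ddiv G_\tau$, with no boundary term. Testing with $v_\tau\phi^2$ gives
$$
\iint\phi^2\mathcal D_\tau\le c+\Big|\iint v_\tau\langle G_\tau,D\phi^2\rangle\Big| .
$$
If $p\ge2$, then $|G_\tau|^2\le c\mathcal D_\tau$, and the last term can be absorbed. If $p<2$, then $|Dv_\tau|^2\le c\mathcal D_\tau$. In that case we write $G_\tau=\partial_e\fint_0^\tau a(Du)(x+\varrho e,t)\dd\varrho$ and integrate by parts, which bounds the last term by $c+c\iint\phi|Dv_\tau|$. In both cases $\mathcal D_\tau$ is bounded in $L^1(Q_R)$ for every $R$.

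Let $k\equiv M/2$. Let $\vartheta$ be Lipschitz, with $\vartheta=0$ on $[0,k/2]$ and $\vartheta=1$ on $[k,\infty)$. By \eqref{asp}, $|\Delta_\tau\vartheta(|Du|)|^2\le c\mathcal D_\tau$. Hence $q\equiv|\partial_e\vartheta(|Du|)|$ is locally in $L^2$, and $q_\tau\equiv\fint_0^\tau q(x+\varrho e,t)\dd\varrho$ converges to $q$ in $L^2(Q_2)$. Consider
$$
E_\tau\equiv Q_2\cap\{v_\tau>k,\ |Du|\le k/2\}.
$$
For a.e.\ $(x,t)\in E_\tau$, the function $\vartheta(|Du|)$ takes both values $0$ and $1$ on the segment $[x,x+\tau e]$. So $q_\tau\ge1/\tau$ on $E_\tau$. It follows first that $|E_\tau|\to0$, and then that $\tau^{-2}|E_\tau|\le\iint_{E_\tau}q_\tau^2\to0$. Since $|Dv_\tau|+|G_\tau|\le c/\tau$,
\begin{equation}\label{bad}
\iint_{E_\tau}\big(|Dv_\tau|^2+|G_\tau|^2\big)\to0 .
\end{equation}

As $\mathcal D_\tau\ge0$, the function $y_\tau\equiv(v_\tau-k)_+$ satisfies $\partial_ty_\tau\le\ddiv(G_\tau\mathbf 1_{\{v_\tau>k\}})$. Outside $E_\tau$ this flux is uniformly parabolic, with constants depending on $p,L,M$. By \eqref{bad}, after even reflection in the conormal case,
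$$
\partial_ty_\tau\le\ddiv(B_\tau Dy_\tau+F_\tau)\quad\text{in }B_2\times(-2,0),
$$
with uniformly elliptic $B_\tau$ and $F_\tau\to0$ in $L^2$. Let $\zeta_\tau$ solve the corresponding equation with zero data on the parabolic boundary. Then $\zeta_\tau\to0$ in $L^2$. The function $M-k-y_\tau+\zeta_\tau$ is a supersolution of the homogeneous equation, and it is nonnegative by the maximum principle. It converges in $L^1$ to $Z\equiv M-\max\{\partial_eu,k\}$. So (L2) gives
$$
\iint_{B_1\times(-1,-2\sigma)}Z\le c(n,p,L,M,\sigma)\inf_{B_1\times(-\sigma,0)}Z .
$$
We apply this to $u_R$. The right-hand side tends to zero as $R\to\infty$, by the definition of $M$. Since $\sigma$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:liou}]
\emph{Case 1: Lemma \ref{lem:tang} applies for some $e$.} By Lemma \ref{lem:stab}, a blow-down limit $u_\infty$ solves the same problem as $u$, and $\partial_eu_\infty\equiv M>0$. Its finite differences in $x'$ and in $t$ are bounded, by \eqref{osc}. They solve uniformly parabolic equations, so they are constant by (L2). Hence $u_\infty=\langle\xi',x'\rangle+c't+\omega(x_n)$. By \eqref{osc}, $c'=0$. The equation now says that $a_n(\xi',\omega')$ is constant. Thus $u_\infty$ is affine, with nonzero slope.

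Apply Proposition \ref{prop:ndeg}(I) to $u_{R_j}$, with $\kappa=M/2$, $K=0$, $\delta_j\to0$, and a constant obstacle lying below $u_{R_j}$. It shows that $u$ has an affine expansion $\ell$ at the origin, and that $|u-\ell|\le c\delta_jr$ in $Q_r$ for $r\le R_j$. Hence $u=\ell$.

\emph{Case 2: there is no such $e$.} In the whole space, $u$ is then constant. In the conormal case $u=u(x,t)$ depends on one space variable $x>0$. It solves $u_t=\partial_xA(u_x)$, where $A(\tau)\equiv a_n(\tau e_n)$, with zero flux at $x=0$. Suppose that $u$ is not constant. Replacing $u$ by $-u$ and $A$ by $-A(-\,\cdot)$ if necessary, we have $M\equiv\sup u_x>0$. In the wedge $\{0<y<x\}$ put
$$
W(x,y,t)\equiv M(x-y)-u(x,t)+u(y,t)\ge0 .
$$
Then $W_t=\ddiv b(DW)$, where
$$
b(z)\equiv\big(A(M)-A(M-z_1),\ A(M+z_2)-A(M)\big).
$$
Since $M\ne0$, this equation is uniformly parabolic, and $b$ satisfies the hypothesis of Lemma \ref{lem:bar} for small $\delta$. On the side $y=0$, the outward flux of $W$ equals $A(M)>0$.

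A blow-down limit of $W$ cannot vanish identically, since $Mx$ does not have zero flux. We now argue as in Lemma \ref{lem:dich}, with normal variable $(x-y)/\sqrt2$ and tangential variable $(x+y)/\sqrt2$. For $-2\le t\le0$ and large $j$, the Harnack inequality bounds $W_{R_j}$ from below on compact subsets of the open wedge. Since $W$ is nonincreasing in $y$, the bound on $\{x-y=\sqrt2\eta\}$ extends to $y=0$.

The comparison with $\delta\Phi^-$ in Lemma \ref{lem:bar}(a) remains valid in the part of the box where $y>0$. Indeed, on $y=0$ the outward flux of the barrier is at most $c\delta<A(M)$, so the new boundary term has the right sign. Scaling back, we get $W\ge c'(x-y)$ everywhere, for some $c'>0$. This means $u_x\le M-c'$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:alt}}

\begin{lemma}\label{lem:flat}
For every $\delta>0$ there is $r_0\equiv r_0(n,p,L,\gamma,\delta)\in(0,1)$ such that the following holds. If $u$ is normalized in $Q_1(X_0)$ and $r\le r_0$, then $|u-\ell_r|\le\delta r$ in $Q_r(X_0)$ for some affine $\ell_r$ with $|D\ell_r|\le1$.
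\end{lemma}

\begin{proof}
Suppose that this fails for $u_j$, $X_j$ and $r_j\to0$. Subtract $u_j(X_j)$ and rescale $Q_{r_j}(X_j)$. The new constants in \eqref{data} tend to zero. By \eqref{osc}, a subsequence of the rescaled solutions converges locally uniformly, and the fields converge to some $a(z)$.

If the rescaled distance from the center to the boundary is unbounded, we recenter and obtain a limit in the whole space. Otherwise, the rescaled obstacles are affine up to $o(1)$ on compact sets, and they are locally bounded above. Along a subsequence they tend locally uniformly either to $-\infty$ or to an affine function. By Lemmas \ref{lem:chain}(ii) and \ref{lem:stab}, Proposition \ref{prop:liou} applies to the limit in all cases. So the limit is affine, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alt}]
Take $\alpha_1,\delta_0$ from Proposition \ref{prop:ndeg}. Let $\delta\equiv\min\{\delta_0,\kappa/6\}$, and take $r_0$ from Lemma \ref{lem:flat}, so small that $r_0^\gamma\le\delta^2$. Then Proposition \ref{prop:ndeg}(I) applies at every scale $r\le r_0$ for which $|D\ell_r|\ge2\kappa$. We claim that
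\begin{equation}\label{drift}
\limsup_{x\to x_0}\frac{|u(x,t_0)-u(X_0)|}{|x-x_0|}\le|D\ell_{r_0}|+4\kappa .
\end{equation}
Let $\xi_i$ be the slope of $\ell_r$ for $r=2^{-i}r_0$. By \eqref{slope}, $|\xi_{i+1}-\xi_i|\le6\delta\le\kappa$. If $|\xi_i|<2\kappa$ for all $i$, the left-hand side of \eqref{drift} is at most $2\kappa+4\delta$. Otherwise, let $i$ be the first index with $|\xi_i|\ge2\kappa$. Then $|\xi_i|\le\max\{|\xi_0|,3\kappa\}$, and Proposition \ref{prop:ndeg} bounds the left-hand side by $|\xi_i|+\kappa$. This proves \eqref{drift}.

If $|D\ell_{r_0}|\ge2\kappa$, Proposition \ref{prop:ndeg} gives (N), with $\sigma\equiv r_0/2$. Suppose that $|D\ell_{r_0}|<2\kappa$, and let $X_1\in Q_\sigma(X_0)$. Rescaling $Q_{1/2}(X_1)$ gives a normalized solution. In the original variables, its affine approximation at the scale $r_0$ is within $\delta r_0/2$ of $u$ in $Q_{r_0/2}(X_1)\subset Q_{r_0}(X_0)$. By \eqref{slope}, its slope is at most $2\kappa+6\delta\le3\kappa$. So \eqref{drift} gives $|Du(X_1)|\le7\kappa=1/2$ for a.e.\ such $X_1$. This is (D).
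\end{proof}

\section{Regularity up to the boundary}\label{sec:final}

\subsection{The gradient bound}
In this subsection $h(1)=1$. The cylinders $Q_R$ have a common center, which either lies on $\{x_n=0\}$ or is so far from it that no boundary terms occur. We start with an a priori estimate, valid for every weight.

\begin{lemma}\label{lem:apriori}
Let $u$ be a solution in $Q_1$ with $|u|\le M$ and $Du\in L^\infty(Q_{3/4})$. Then $|Du|\le c(n,p,L,\gamma,K,M)$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
By \eqref{slope}, alternative (N) implies $\kappa\le2r^{-1}\sup|u|+2cr^{\alpha_1}$ for all $r\le\sigma$. So there is $\e_0\equiv\e_0(n,p,L,\gamma)>0$ such that every normalized solution with $|u|\le\e_0$ satisfies (D).

Let $N\equiv1+M/\e_0$ and $\varrho\equiv N/\mu$. Note that $\varrho^2/h(\mu)=\varrho N/H(\mu)$. By \eqref{Kscale}, there is $\mu_*$, with the dependence stated in the lemma, such that $\varrho^2/h(\mu)\le\varrho$ and $K(\varrho,\mu)\le1$ whenever $\mu\ge\mu_*$.

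Put $\mu(R)\equiv\sup_{Q_R}|Du|$ and let $1/2\le R<R'\le3/4$. Suppose that $\mu\equiv\mu(R')\ge\mu_*+N/(R'-R)$. Then $Q_\varrho(X_0;\mu)\subset Q_{R'}$ for every $X_0\in Q_R$. Rescaling this cylinder gives a normalized solution bounded by $M/N\le\e_0$. So (D) holds at every such $X_0$, and $\mu(R)\le\mu/2$. In all cases, therefore,
$$
\mu(R)\le\tfrac12\mu(R')+\mu_*+\frac N{R'-R}.
$$
We iterate this along $R_i=\frac34-\frac14(\frac23)^i$ and use $\mu(3/4)<\infty$.
\end{proof}

\begin{proposition}\label{prop:lip}
Let $h$ be a multiple of \eqref{hp}. Let $u$ be a solution in a relative neighborhood of $\overline{Q_1}$, with $|u|,|\psi|\le M$. Then $|Du|\le c(n,p,L,\gamma,K,M)$ in $Q_{1/2}$.
\end{proposition}

\begin{proof}
\emph{Step 1. Regularized fields.} For small $\e>0$ consider the weight $h_\e(\tau)\equiv h(\min\{\max\{\tau,\e\},1/\e\})$. Let $0\le\vartheta\le1$ be supported in $[\e,1/\e]$, with $\vartheta=1$ on $I\equiv[2\e,1/(2\e)]$ and $|\vartheta'(\tau)|\le2/\tau$. Let $\pi_R$ be the projection onto $\overline{B_R}$, and set
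$$
a^\e(X,z)\equiv\vartheta(|z|)a(X,z)+c_*\big[h(\e)\pi_{2\e}z+h(1/\e)(z-\pi_{1/(4\e)}z)\big].
$$
The Jacobian of the bracket is nonnegative and at most $ch_\e(|z|)$. It is at least $h_\e(|z|)/c$ when $|z|\notin I$. The term containing $\vartheta'$ is at most $2Lh_\e(|z|)$ and vanishes for $|z|\in I$. So for large $c_*\equiv c_*(p,L)$, the matrix $\partial_za^\e$ is bounded and elliptic in proportion to $h_\e(|z|)$.

Since $p>1$, the mean of $h_\e(|\cdot|)$ over a segment $[\tilde z,z]$ is comparable to $h_\e(|z|+|\tilde z|)$. Hence $a^\e$ satisfies \eqref{asp} and \eqref{data} with the weight $h_\e$ and constants independent of $\e$. It also satisfies them with $h\equiv1$ and constants depending on $\e$. Finally, $a^\e\to a$ uniformly for bounded $z$.

\emph{Step 2. Regularized boundary values.} There are smooth $U_i,G_i,f_i$ on $\overline{Q_1}$ such that
\begin{gather*}
\partial_tU_i=\ddiv G_i+f_i,\qquad|U_i|\le M+1,\qquad|f_i|\le K,\\
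U_i\to u\ \text{ and }\ DU_i\to Du\ \text{ in }L^p,\qquad G_i\to a(X,Du)\ \text{ in }L^{p'},\\
U_i\ge\psi\ \text{ and }\ G_{i,n}\le0\ \text{ on }\Sigma_1,\qquad\omega_i\equiv\int_{\Sigma_1}(U_i-\psi)|G_{i,n}|\dd S\to0 .
\end{gather*}
To construct them, first mollify $u$, $G$ and $f$ in $(x',t)$, and recall \eqref{compl}. After this, $\partial_nu_i$ and $\partial_nG_{i,n}=\partial_tu_i-\ddiv'G_i'-f_i$ are integrable, together with all their derivatives in $(x',t)$. So $u_i$ and $G_{i,n}$ are continuous up to $\{x_n=0\}$, where $G_{i,n}=-\m_i$. Next, mollify in $x_n$ with a one-sided kernel at a much smaller scale. Finally, add small constants to restore the two signs. The masses of $\m_i$ are locally bounded, so these constants do not affect the last limit.

\emph{Step 3. Regularized solutions.} Fix $i$ and $\e$. For $N\ge1$, the theory of monotone operators \cite{Lio} gives a solution $v$ of
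$$
v_t=\ddiv a^\e(X,Dv)+f_i\ \text{ in }Q_1,\qquad-a^\e_n(X,Dv)=N(\psi-v)_+\ \text{ on }\Sigma_1,
$$
with $v=U_i$ on the rest of the parabolic boundary. By the maximum principle, $|v|\le M+1+K$. Let $y\equiv v-U_i$. On $\Sigma_1$ we have $y\le v-\psi$ and $-y\le U_i-\psi+(\psi-v)_+$. Testing with $y$ up to time $t$ and using Young's inequality, we get
\begin{multline}\label{pen}
\frac12\int y(\cdot,t)^2\dd x+\iint\langle a^\e(X,Dv)-G_i,Dy\rangle+\frac N2\int(\psi-v)_+^2\dd S\\\le\omega_i+\frac{c(i)}N .
\end{multline}
Thus $Dv$ is bounded in $L^2$ and $(\psi-v)_+\to0$ in $L^2(\Sigma_1)$ as $N\to\infty$. By Lemma \ref{lem:stab}, a subsequence converges to a solution $v_i$ of the Signorini problem with data $a^\e,f_i,\psi$.

Regard this as a problem with $h\equiv1$. Rescale $Q_\varrho(X_0;\mu)$, with $\varrho$ small and then $\mu$ large. Then \eqref{flat} holds with $\ell=0$, uniformly for $X_0\in Q_{7/8}$. Proposition \ref{prop:ndeg}(II) gives $\osc_{Q_r(X_0)}v_i\le c(\e)r$ for small $r$, so $Dv_i\in L^\infty(Q_{3/4})$. Now Lemma \ref{lem:apriori}, used with the weight $h_\e$, gives $|Dv_i|\le c$ in $Q_{1/2}$, with $c$ independent of $i$ and $\e$.

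\emph{Step 4. Convergence.} Let $E_i\equiv|G_i-a^\e(X,DU_i)|$. For fixed $i$, it is bounded uniformly in small $\e$. The integrand of the second term in \eqref{pen} is at least
$$
c^{-1}h_\e(|Dy|+|DU_i|)|Dy|^2-E_i|Dy| .
$$
Where this is negative, either $|Dy|\le|DU_i|$ or $|Dy|\,h_\e(|Dy|)\le cE_i$. If $\e=\e(i)$ is small enough, the latter forces $|Dy|\le1/\e$, and then $|Dy|\le1+cE_i^{1/(p-1)}$. We may also choose $\e(i)$ so that $E_i\to0$ in $L^{p'}$. Hence
$$
\iint_{Q_1}(v_i-U_i)^2\le2\omega_i+c\iint_{Q_1}E_i\big(1+|DU_i|+E_i^{1/(p-1)}\big)\to0 .
$$
So $v_i\to u$ in $L^2$, and the gradient bound passes to $u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We cover $\mathcal K$ by finitely many interior cylinders and flattened boundary cylinders. By Proposition \ref{prop:lip}, $|Du|\le\mu_0$ near $\mathcal K$ for some $\mu_0\ge1$. By \eqref{osc}, $u$ is continuous there. Choose $\varrho_0$ so small that $K(\varrho_0,\mu_0)\le1$ and that this bound holds in $Q_{\varrho_0}(X_0;\mu_0)$ for all $X_0\in\mathcal K$. Below, $C$ and the relation $\approx$ have the same dependence as $\lambda$.

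Let $\sigma,\alpha_1$ be as in Proposition \ref{prop:alt}, and put
$$
\varrho_i\equiv\theta^i\varrho_0,\qquad\mu_i\equiv2^{-i}\mu_0=\mu_0(\varrho_i/\varrho_0)^\alpha,\qquad\text{where }\theta^\alpha=\tfrac12 .
$$
By \eqref{Kscale}, $K(\varrho_{i+1},\mu_{i+1})\le c(p)\theta^\gamma K(\varrho_i,\mu_i)$. So we can fix $\theta\equiv\theta(n,p,L,\gamma)$ so small that $\alpha\le\min\{\alpha_1,1/p\}$ and, for all $i$,
$$
K(\varrho_i,\mu_i)\le1,\qquad Q_{\varrho_{i+1}}(X_0;\mu_{i+1})\subset Q_{\sigma\varrho_i}(X_0;\mu_i).
$$
Suppose that $|Du|\le\mu_i$ in $Q_{\varrho_i}(X_0;\mu_i)$. Rescaling this cylinder gives a normalized solution. If (D) holds for it, the same bound holds with $i+1$. Let $i_*\le\infty$ be the first index at which (D) fails. Then $\varrho_{i_*}$ is the last degenerate scale.

If $i_*=\infty$, let $\ell\equiv u(X_0)$. Otherwise (N) gives an affine $\ell$ with $\kappa\mu_{i_*}\le|D\ell|\le2\mu_{i_*}$ and
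\begin{equation}\label{small}
|u-\ell|\le c\mu_{i_*}r(r/\varrho_{i_*})^{\alpha}\le Cr^{1+\alpha}\quad\text{in }Q_r(X_0;\mu_{i_*}),\qquad r\le\sigma\varrho_{i_*}.
\end{equation}
In both cases, for $i<i_*$, \eqref{osc} gives
\begin{equation}\label{large}
|u-\ell|\le c\mu_ir\le Cr^{1+\alpha}\quad\text{in }Q_r(X_0;\mu_i),\qquad\sigma\varrho_{i+1}<r\le\sigma\varrho_i .
\end{equation}
In particular, $u(\cdot,t_0)$ is differentiable at $x_0$, and $Du(X_0)=D\ell$.

Let $\mu(r)$ be the parameter of the cylinder of radius $r$ in \eqref{small} or \eqref{large}. Then $\mu(r)\approx\vp(r)$. For $N\ge1$ we have $\vp(r)\le\vp(Nr)\le N^\alpha\vp(r)$. Since $\alpha p\le1$, it follows that $h(\mu(Nr))\le CNh(\vp(r))$. Hence, for a large fixed $N$,
$$
Q_r(X_0;\vp(r))\subset Q_{Nr}(X_0;\mu(Nr)).
$$
This proves \eqref{main1} in the flat coordinates. Returning to the original ones changes $\ell$ by $O(r^{1+\gamma})$, and changes radii and slopes by bounded factors. These factors are absorbed by increasing $N$.

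To prove \eqref{main2}, let $t_1\le t_2$. We may assume that $r\equiv d(X_1,X_2)^{1/2}$ is small. Then $|x_1-x_2|\le r^2$ and $t_2-t_1\le r^4$. The cylinder $Q_{2r}(X_2;\vp(2r))$ has height at least $r^3/C$, so it contains $(B_r(x_1)\cap\Omega)\times\{t_1\}$. On this set the affine expansions at $X_1$ and $X_2$ differ by at most $Cr^{1+\alpha}$. Therefore $|Du(X_1)-Du(X_2)|\le Cr^\alpha$. \qed

\subsection{Proof of Theorem \ref{thm:half}}
We use the optimal regularity theorem of \cite{DGPT}. It states that a bounded solution of the Signorini problem for the heat equation in $Q_1$, with zero obstacle, lies in the parabolic H\"older class $C^{3/2,3/4}$ in smaller cylinders, up to the flat side. The norm is controlled by the suprema of the solution and its gradient. After a linear change of variables, Proposition \ref{prop:unif} therefore holds with $\alpha_0=1/2$ for linear symmetric fields. For such fields the interior, Dirichlet and conormal cases are classical.

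Flatten the boundary, let $\mu$ bound $|Du|$ near $X_0$, and put $2\kappa\equiv|Du(X_0)|/\mu$. Given $\delta>0$, Theorem \ref{thm:main} and \eqref{Kscale} show that rescaling $Q_\varrho(X_0;\mu)$ yields \eqref{flat} and (I) when $\varrho$ is small. The rescaled field $a^0$ at the center does not depend on $\varrho$, and it does not change in the iteration which proves Proposition \ref{prop:ndeg}.

Thus we need Lemma \ref{lem:impr} only for $a^j=a^0$, and $\delta_0$ may depend on $a^0$. In its proof $\xi_j\to\xi\ne0$, so the limit field is $b(z)=\partial_za^0(\xi)z$, which is linear and symmetric. Hence \eqref{limit} holds with $\alpha_0=1/2$, and we may take $\alpha_1=\beta$ for any $0<\beta<\gamma/2$. Proposition \ref{prop:ndeg} now gives the assertion. \qed

\begin{thebibliography}{99}

\bibitem{ALS} J. Andersson, E. Lindgren and H. Shahgholian, \emph{Optimal regularity for the obstacle problem for the $p$-Laplacian}, J. Differential Equations \textbf{259} (2015).

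\bibitem{AM} J. Andersson and H. Mikayelyan, \emph{$C^{1,\alpha}$ regularity for solutions to the $p$-harmonic thin obstacle problem}, Int. Math. Res. Not. (2011).

\bibitem{Ar} G. Aronsson, \emph{Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$}, Manuscripta Math. \textbf{56} (1986).

\bibitem{A} I. Athanasopoulos, \emph{Regularity of the solution of an evolution problem with inequalities on the boundary}, Comm. Partial Differential Equations \textbf{7} (1982).

\bibitem{AC} I. Athanasopoulos and L. A. Caffarelli, \emph{Optimal regularity of lower dimensional obstacle problems}, Zap. Nauchn. Sem. POMI \textbf{310} (2004).

\bibitem{BSS} J. da Silva Bessa, P. H. da Costa Silva and A. Pio Sousa, \emph{Regularity to thin obstacle problem in Orlicz spaces}, arXiv:2602.01255.

\bibitem{BLOP} S.-S. Byun, K.-A. Lee, J. Oh and J. Park, \emph{Regularity results of the thin obstacle problem for the $p(x)$-Laplacian}, J. Funct. Anal. \textbf{276} (2019).

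\bibitem{C} L. A. Caffarelli, \emph{Further regularity for the Signorini problem}, Comm. Partial Differential Equations \textbf{4} (1979).

\bibitem{DGPT} D. Danielli, N. Garofalo, A. Petrosyan and T. To, \emph{Optimal regularity and the free boundary in the parabolic Signorini problem}, Mem. Amer. Math. Soc. \textbf{249} (2017), no. 1181.

\bibitem{DB} E. DiBenedetto, \emph{Degenerate parabolic equations}, Springer, 1993.

\bibitem{DF} E. DiBenedetto and A. Friedman, \emph{H\"older estimates for nonlinear degenerate parabolic systems}, J. Reine Angew. Math. \textbf{357} (1985).

\bibitem{DS} L. Di Fazio and E. Spadaro, \emph{Regularity of solutions to nonlinear thin and boundary obstacle problems}, Adv. Math. \textbf{401} (2022).

\bibitem{DL} G. Duvaut and J.-L. Lions, \emph{Inequalities in mechanics and physics}, Springer, 1976.

\bibitem{KN} S. Kim and K. Nystr\"om, \emph{Higher order interpolative geometries and gradient regularity in evolutionary obstacle problems}, arXiv preprint, 2023.

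\bibitem{KMN} T. Kuusi, G. Mingione and K. Nystr\"om, \emph{Sharp regularity for evolutionary obstacle problems, interpolative geometries and removable sets}, J. Math. Pures Appl. \textbf{101} (2014).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{Li1} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate parabolic equations}, Nonlinear Anal. \textbf{14} (1990).

\bibitem{Li2} G. M. Lieberman, \emph{Boundary and initial regularity for solutions of degenerate parabolic equations}, Nonlinear Anal. \textbf{20} (1993).

\bibitem{Lio} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.

\bibitem{MS} E. Milakis and L. Silvestre, \emph{Regularity for the nonlinear Signorini problem}, Adv. Math. \textbf{217} (2008).

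\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007).

\bibitem{T} N. S. Trudinger, \emph{Pointwise estimates and quasilinear parabolic equations}, Comm. Pure Appl. Math. \textbf{21} (1968).

\bibitem{U} N. N. Ural'tseva, \emph{H\"older continuity of gradients of solutions of parabolic equations with boundary conditions of Signorini type}, Dokl. Akad. Nauk SSSR \textbf{280} (1985).

\end{thebibliography}

\end{document}
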